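\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\fJ}{{\mathfrak J}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ot}{\otimes}
\newcommand{\sub}{\subset}
\newcommand{\ov}{\overline}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\grk}{\operatorname{grk}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
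\newcommand{\meas}{\operatorname{meas}}

\title{Integer zeros of systems of forms of almost linear rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f_1,\ldots,f_r$ be integral forms of degree $d\ge 2$. We show that the Hardy--Littlewood asymptotic formula for their common integer zeros holds if every nontrivial rational linear combination of them has Birch rank, or Schmidt rank, at least $C(d)\,r\log(2r)$. The theorems of Schmidt, Dietmann and Schindler require rank of order $r^2$. The new bound is optimal in $r$ up to the logarithm. The main step is a Galois descent theorem bounding the dimension of the variety of complex linear combinations of small rank.
\end{abstract}

\maketitle

\section{Introduction}

Let $f=(f_1,\ldots,f_r)$ be a collection of forms of degree $d\ge 2$ in $n$ variables with integer coefficients. For $\la\in\C^r$ we write $\la\cdot f=\la_1f_1+\ldots+\la_rf_r$. The forms $\la\cdot f$ with $\la\in\Q^r$ make up the {\it rational pencil} of $f$. Recall that the {\it Birch rank} $\rk(F)$ of a form $F$ is the codimension of the locus $\nabla F=0$ in $\C^n$. The {\it Schmidt rank} $h(F)$ of a rational form is the least $h$ such that $F=g_1g'_1+\ldots+g_hg'_h$, with $g_i,g'_i$ rational forms of positive degree.

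By a {\it box} we mean a product $\BB\sub[-1,1]^n$ of intervals of positive length at most $1$. We call $f$ a {\it Hardy--Littlewood system} if for every box $\BB$ the singular series $\fS$ and the singular integral $\fJ$ (see Sec.\ \ref{formula-sec}) converge absolutely, and for some $\eta>0$,
\begin{equation}\label{HL-eq}
\#\{x\in P\BB\cap\Z^n \ |\ f(x)=0\}=\fS\fJ\, P^{n-dr}+O(P^{n-dr-\eta}).
\end{equation}
The product $\fS\fJ$ is then positive provided $f$ has a nonsingular zero in the interior of $\BB$ and over every $\Q_p$. So such a system satisfies the smooth Hasse principle.

Extending the work of Birch \cite{Birch}, Schmidt \cite{Schmidt} proved that \eqref{HL-eq} holds if $h(\la\cdot f)\ge C(d)r^2$ for all nonzero $\la\in\Q^r$. Dietmann \cite{Dietmann} and Schindler \cite{Schindler} showed that it is enough to have
\begin{equation}\label{DS-eq}
\rk(\la\cdot f)>(d-1)2^{d-1}r(r+1) \quad\text{for all nonzero } \la\in\Q^r.
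\end{equation}
These theorems put no restriction on the singularities of the variety $f=0$. Rydin Myerson obtained conditions linear in $r$ for quadratic forms whose {\it real} pencil has large rank \cite{RM1}, for smooth complete intersections of cubics \cite{RM2}, and for generic systems of any degree \cite{RM3}. His method needs a saving proportional to $r$ from every nonzero real combination of the forms. Since the least rank can drop by a factor of $r$ in passing from $\Q$ to $\R$, this does not lower the order of magnitude in \eqref{DS-eq}.

It is natural to ask what the correct power of $r$ in Schmidt's theorem is. Our first result shows that it is the first power. Set
$$c(d):=2^{d+2}d(d-1)^2, \qquad H_r:=1+\frac12+\ldots+\frac1r.$$

\medskip

\noindent
{\bf Theorem A}. {\it (i) If $\rk(\la\cdot f)>c(d)\cdot rH_r$ for all nonzero $\la\in\Q^r$, then $f$ is a Hardy--Littlewood system.

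\noindent
(ii) There is a constant $C(d)$ such that the same is true if $h(\la\cdot f)\ge C(d)\, r\log(2r)$ for all nonzero $\la\in\Q^r$.}

\medskip

Part (i) improves on \eqref{DS-eq} as soon as $r+1>8d(d-1)H_r$. A bound of order at least $r$ is necessary. Indeed, let $k$ be a totally real number field of degree $r$, and let $f$ be obtained by writing
$$x_1^d-x_2^d+\ldots+x_{2d-3}^d-x_{2d-2}^d, \qquad x_i\in k,$$
in an integral basis of $k$. Every nonzero form in the rational pencil has Birch rank $n=(2d-2)r$. However, there are $\gg P^{(d-1)r}$ zeros in $[-P/2,P/2]^n$, while $n-dr=(d-2)r$. Note that here the real pencil contains forms of rank $2d-2$. We do not know whether the logarithm in Theorem A can be removed.

In fact, we can allow the rational pencil to contain forms of much smaller rank, provided they do not fill large subspaces. For $1\le j\le r$ let us set
$$G_j:=\min_{W\sub\Q^r,\ \dim W=j}\ \max_{\la\in W}\ \rk(\la\cdot f),$$
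so that $G_1\le\ldots\le G_r$. From now on we assume that $f_1,\ldots,f_r$ are linearly independent, i.e., $G_1>0$.

\medskip

\noindent
{\bf Theorem B}. {\it If
$$\theta:=c(d)\cdot H_r\cdot\Bigl(\frac1{G_1}+\ldots+\frac1{G_r}\Bigr)<1,$$
then $f$ is a Hardy--Littlewood system.}

\medskip

For example, it is enough to have $G_j>c(d)H_r^2\cdot j$ for all $j$. So individual forms may have rank of order $(\log r)^2$.

The example above shows that we cannot avoid real combinations of small rank. Instead we prove that there are few of them. Let $g(\la)$ be the geometric rank of the $d$-linear form associated with $\la\cdot f$ (see Sec.\ \ref{grk-sec}), and set
$$\Sigma_\rho:=\{\la\in\C^r \ |\ g(\la)\le\rho\}.$$

\medskip

\noindent
{\bf Theorem C}. {\it For every $\rho\ge0$ one has
$$\dim\Sigma_\rho\le 2d\rho\cdot\Bigl(\frac1{G_1}+\ldots+\frac1{G_r}\Bigr).$$}

\medskip

The known descent statements for pencils concern the least rank and lose a factor of order $r$ (see \cite[Thm.\ A]{KP} for the slice rank and \cite[Sec.\ 2]{BL} for the Birch rank). Theorem C says that a large loss can occur only along a variety of small dimension. To prove it we use the fact that a canonical destabilizing object is defined over the ground field. This principle goes back to \cite{HN} and \cite{Kempf}, and was applied to ranks of tensors and polynomials in \cite{Derksen}, \cite{KP} and \cite{DW}. We combine it with a fractional covering inequality for the geometric rank. The proof of the latter uses evaluation and interpolation of polynomials, as in \cite{CY}, and a Wronskian argument of the kind used for subspace designs in \cite{GK}.

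The analytic part is based on the repulsion principle of Bentkus--G\"otze \cite{BG}, M\"uller \cite{Muller} and Rydin Myerson \cite{RM1}. The closest earlier use of it is by Dietmann and Wooley \cite{DW}, who, for systems of cubic forms, apply it with two exponents to allow for finitely many exceptional directions. We apply it with $r$ exponents, one for each possible dimension of $\Sigma_\rho$. The factor $H_r$ comes from adding up their contributions.

\section{Geometric rank in a pencil}

\subsection{Definition and basic properties}\label{grk-sec}

Let $T$ be a $d$-linear form on a finite dimensional complex vector space $V$. Following \cite{KMZ}, we define the {\it geometric rank} $\grk(T)$ as the codimension in $V^{d-1}$ of the cone
$$Z(T):=\{(h_1,\ldots,h_{d-1}) \ |\ T(h_1,\ldots,h_{d-1},\cdot)=0\}.$$
We denote by $T_\la(h_1,\ldots,h_d)=\partial_{h_1}\cdots\partial_{h_d}(\la\cdot f)$ the $d$-linear form on $\C^n$ associated with $\la\cdot f$, and we set $g(\la):=\grk(T_\la)$. The following facts are well known.

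\begin{lemma}\label{grk-lem}
(i) One has $\grk(T+T')\le\grk(T)+\grk(T')$.

\noindent
(ii) The geometric rank is additive on direct sums, and does not change under pullback by a surjective linear map.

\noindent
(iii) The set $\Sigma_\rho$ is a Zariski closed cone, stable under $\Aut(\C)$.

\noindent
(iv) One has $\rk(\la\cdot f)\le g(\la)\le n$.
\end{lemma}

\begin{proof}
The codimension of an intersection of two cones is at most the sum of their codimensions. Applying this to $Z(T)\cap Z(T')\sub Z(T+T')$ we get (i). Applying it to the intersection of $Z(T_\la)$ with the diagonal, which is the locus $\nabla(\la\cdot f)=0$, we get the first inequality in (iv). The second holds since $Z(T_\la)$ is given by $n$ equations. Part (ii) follows from the definition. Part (iii) follows from the upper semicontinuity of the dimension of the projectivization of $Z(T_\la)$, and from the fact that $f$ is defined over $\Q$.
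\end{proof}

\subsection{A fractional covering inequality}

Suppose that a subspace $W\sub\C^r$ is spanned by subspaces on which $g\le\rho$, each of which accounts for a fraction $\ka$ of $W$. Subadditivity alone may require about $\ka^{-1}\log\dim W$ of them to span $W$. The next result removes this logarithm.

\begin{prop}\label{cover-prop}
Let $E_1,\ldots,E_N\sub W\sub\C^r$ be linear subspaces with $E_i\sub\Sigma_\rho$. Let $\ka>0$, and assume that for every subspace $W'\sub W$ one has
\begin{equation}\label{cover-eq}
\frac1N\sum_{i=1}^N\dim E_i/(E_i\cap W')\ge\ka\cdot\dim W/W'.
\end{equation}
Then $g(\la)\le d\rho/\ka$ for all $\la\in W$.
\end{prop}

We need an interpolation lemma. Let $A_D\sub\C[t]$ be the space of polynomials of degree $<D$, and let $\ev_a\in A_D^*$ be the evaluation at $a\in\C$.

\begin{lemma}\label{interp-lem}
Assume \eqref{cover-eq}, and set $M=r+\lceil D/(N\ka)\rceil$. Then there exist $a_{ij}\in\C$, where $1\le i\le N$, $1\le j\le M$, such that
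$$W\ot A_D^*=\sum_{i,j}E_i\ot\ev_{a_{ij}}.$$
\end{lemma}

\begin{proof}
Given monic polynomials $p_1,\ldots,p_N$ of degree $M$, consider the linear map
\begin{equation}\label{mod-eq}
\Hom(W,A_D)\to\bigoplus_{i=1}^N\Hom(E_i,A_M): \ v\mapsto(v|_{E_i} \bmod p_i)_i.
\end{equation}
If each $p_i$ has distinct roots $a_{i1},\ldots,a_{iM}$, then the kernel of this map is the annihilator of $\sum E_i\ot\ev_{a_{ij}}$. Injectivity of \eqref{mod-eq} is an open condition on the coefficients of the $p_i$. So it is enough to check it for $p_i=(t-i)^M$.

Suppose $v\neq0$ is in the kernel. Set $u=\dim v(W)$ and $u_i=\dim v(E_i)$. Then $1\le u\le r$, and \eqref{cover-eq} applied to $W'=\ker v$ gives $\sum u_i\ge N\ka u$. The Wronskian of a basis of $v(W)$ is a nonzero polynomial of degree $<uD$, and up to a scalar it does not depend on the basis. Let us compute it in a basis extending a basis of $v(E_i)$. Every element of $v(E_i)$ is divisible by $(t-i)^M$, so its derivatives of order $<u$ are divisible by $(t-i)^{M-r}$. Hence, the Wronskian is divisible by $(t-i)^{u_i(M-r)}$. Since this holds for every $i$, we get
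$$N\ka u(M-r)\le\sum_i u_i(M-r)<uD,$$
which contradicts the choice of $M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cover-prop}]
Fix $m\ge1$ and set $D=dm$. With $\mu\in\C^r$ and $\psi\in A_D^*$ we associate the $d$-linear form
$$(v_1,\ldots,v_d)\mapsto\psi\bigl(T_\mu(v_1(t),\ldots,v_d(t))\bigr)$$
on $\C^n\ot A_m$. This extends to a linear map from $\C^r\ot A_D^*$ to the space of $d$-linear forms. The form associated with $\mu\ot\ev_a$ is the pullback of $T_\mu$ under the evaluation at $a$, so it has geometric rank $g(\mu)$.

Now let $\la\in W$. Evaluation at $1,\ldots,m$ identifies $\C^n\ot A_m$ with $(\C^n)^m$. So the form associated with $\la\ot(\ev_1+\ldots+\ev_m)$ is the direct sum of $m$ copies of $T_\la$. On the other hand, by Lemma \ref{interp-lem}, we can write
$$\la\ot(\ev_1+\ldots+\ev_m)=\sum_{i,j}\mu_{ij}\ot\ev_{a_{ij}}$$
with $\mu_{ij}\in E_i$. Hence, by Lemma \ref{grk-lem},
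$$m\cdot g(\la)\le NM\rho\le\Bigl(\frac{dm}{\ka}+N(r+1)\Bigr)\rho.$$
It remains to divide by $m$ and let $m\to\infty$.
\end{proof}

\subsection{Proof of Theorem C}

Set $s=\dim\Sigma_\rho$.

\medskip

\noindent
{\bf Step 1}. {\it There are $s$-dimensional subspaces $E_1,\ldots,E_N\sub\Sigma_{2\rho}$ permuted by $\Aut(\C)$.}

By Lemma \ref{grk-lem}(iii), the variety $\Sigma_\rho$ is defined over $\Q$. Choose a smooth $\ov{\Q}$-point $y$ on an $s$-dimensional component, and let $E\sub\C^r$ be the tangent space to this component at $y$. Every $v\in E$ is the limit of $(y(t)-y)/t$ for an analytic arc $y(t)$ in $\Sigma_\rho$ with $y(0)=y$. These vectors lie in $\Sigma_{2\rho}$ by subadditivity. Since $\Sigma_{2\rho}$ is closed, $E\sub\Sigma_{2\rho}$. As $E$ is defined over $\ov{\Q}$, it has finitely many conjugates, and we take them as $E_1,\ldots,E_N$.

\medskip

\noindent
{\bf Step 2}. For a subspace $W\sub\C^r$ and for $0\le\ka\le1$ let us set
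$$\phi(W):=\frac1N\sum_{i=1}^N\dim(E_i\cap W), \qquad m(\ka):=\max_W\,(\phi(W)-\ka\dim W).$$
Since $\phi(W+W')+\phi(W\cap W')\ge\phi(W)+\phi(W')$, the sum of two subspaces attaining the maximum also attains it. So there is a unique largest such subspace $W_\ka$. It is stable under $\Aut(\C)$, hence it is defined over $\Q$.

The function $m(\ka)$ is the maximum of finitely many affine functions, and its derivative is $-\dim W_\ka$ away from finitely many points. Also, $m(0)=s$ and $m(1)=0$. Therefore,
\begin{equation}\label{int-eq}
s=\int_0^1\dim W_\ka\,d\ka.
\end{equation}

\medskip

\noindent
{\bf Step 3}. Let $\ka>0$. For any $W'\sub W_\ka$ we have $\phi(W_\ka)-\phi(W')\ge\ka\dim W_\ka/W'$. This is the condition \eqref{cover-eq} for the subspaces $E_i\cap W_\ka$ of $W_\ka$. By Proposition \ref{cover-prop}, we get $g\le2d\rho/\ka$ on $W_\ka$. Since $W_\ka$ is defined over $\Q$, Lemma \ref{grk-lem}(iv) gives $G_j\le2d\rho/\ka$ for all $j\le\dim W_\ka$. Thus,
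$$\dim W_\ka\le\#\{j \ |\ \ka\le2d\rho/G_j\}.$$
Substituting this into \eqref{int-eq} we obtain $s\le\sum_j2d\rho/G_j$. \qed

\section{Large values of exponential sums}

From now on we fix a box $\BB$, write $e(t)=e^{2\pi it}$, and set
$$S(\alpha):=\sum_{x\in P\BB\cap\Z^n}e(\alpha\cdot f(x)), \qquad \alpha\in\R^r.$$
We denote by $|\cdot|$ the maximum norm, and by $\|\cdot\|$ the distance to the nearest integer vector in this norm. For $h=(h_1,\ldots,h_{d-1})$ we view $T_\la(h,\cdot)$ as a vector with $n$ coordinates. We assume $P$ to be large. Implied constants may depend on $f$, $\BB$ and on fixed parameters such as $\de$ and $\eps$, but not on $P$, $B$, $\alpha$ or $\beta$.

The goal of this section is the following estimate, in which $\theta$ is the number defined in Theorem B.

\begin{theorem}\label{level-thm}
For any $\de>0$ and $\eps>0$ one has
$$\meas\{\alpha\in[0,1]^r \ |\ |S(\alpha)|\ge P^{n-\de}\}\ll P^{-dr+\theta\de+\eps}.$$
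\end{theorem}

We prove it in Sec.\ \ref{level-sec}, once two auxiliary estimates are in place.

\subsection{Weyl's inequality and repulsion}

For $\beta\in\R^r$ and $1<B\le P$ let us set
$$U(\beta,B):=B^{-(d-1)n}\cdot\#\{h\in(\Z^n)^{d-1} \ |\ |h|\le B,\ \|T_\beta(h,\cdot)\|\le B^{d-1}P^{-d}\}.$$
We use the standard consequence of Weyl differencing and Davenport's shrinking lemma (see \cite[Sec.\ 2]{Birch} and \cite[Sec.\ 3]{RM1}). Namely, let $F$ be a real polynomial of degree $\le d$ with the degree $d$ part $\beta\cdot f$, and let $\mathcal R\sub\R^n$ be a product of intervals of length $\le P$. Then
\begin{equation}\label{Weyl-eq}
\Bigl|P^{-n}\sum_{x\in\mathcal R\cap\Z^n}e(F(x))\Bigr|^{2^{d-1}}\ll P^{\eps}\,U(\beta,B),
\end{equation}
uniformly in $\mathcal R$ and in the terms of $F$ of lower degree. The next lemma is the repulsion principle of \cite{RM1}.

\begin{lemma}\label{repulsion-lem}
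If $|S(\alpha)|\ge P^{n-\de}$ and $|S(\alpha+\beta)|\ge P^{n-\de}$, then $U(\beta,B)\gg P^{-2^d\de-\eps}$.
\end{lemma}

\begin{proof}
We have
$$S(\alpha+\beta)\ov{S(\alpha)}=\sum_z\sum_xe\bigl(\beta\cdot f(x+z)+\alpha\cdot(f(x+z)-f(x))\bigr).$$
Here $z$ takes $O(P^n)$ values, and $x$ runs over the integer points of $P\BB\cap(P\BB-z)$. So one of the inner sums is $\gg P^{n-2\de}$ in absolute value. Its phase has the degree $d$ part $\beta\cdot f$, and we can apply \eqref{Weyl-eq}.
\end{proof}

\subsection{Counting solutions of a multilinear inequality}

\begin{lemma}\label{count-lem}
Let $\CC\sub\R^r$ be a compact set, and let $u\ge1$ be an integer such that $g(\la)>(d-1)(u-1)$ for all $\la\in\CC$. Then, uniformly in $\la\in\CC$ and $B\ge1$,
$$\#\{h\in(\Z^n)^{d-1} \ |\ |h|\le B,\ |T_\la(h,\cdot)|\le1\}\ll B^{(d-1)n-u}.$$
\end{lemma}

\begin{proof}
By compactness, it is enough to prove this for $\la$ near a given point $\la_0\in\CC$. Note that $u\le n$ by Lemma \ref{grk-lem}(iv). The tuples of nonzero vectors in $Z(T_{\la_0})$ define a subvariety $\ov Z\sub(\P^{n-1})^{d-1}$ of dimension at most $(d-1)(n-1)-g(\la_0)$. The $u$-dimensional subspaces of $\C^n$ containing a given line have codimension $n-u$ in the Grassmannian. Hence, the tuples $(V_1,\ldots,V_{d-1})$ of $u$-dimensional subspaces such that $\prod\P V_i$ meets $\ov Z$ have codimension at least
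$$(d-1)(n-u)-(d-1)(n-1)+g(\la_0)>0.$$
So we can choose subspaces $V_i$ defined over $\Q$ such that $\prod\P V_i$ does not meet $\ov Z$. Then for some $c>0$ and all $\la$ near $\la_0$ we have
\begin{equation}\label{lower-eq}
|T_\la(y_1,\ldots,y_{d-1},\cdot)|\ge c\,|y_1|\cdots|y_{d-1}| \quad\text{for } y_i\in V_i.
\end{equation}

Set $\Lambda_i=V_i\cap\Z^n$. The integer points of $[-B,B]^n$ lie in $O(B^{n-u})$ cosets of $\Lambda_i$. Subtracting one solution in each coset, we see that for any linear map $L$ and any $t>0$,
$$\#\{x\in\Z^n \ |\ |x|\le B,\ |Lx|\le t\}\ll B^{n-u}\cdot\#\{y\in\Lambda_i \ |\ |y|\le2B,\ |Ly|\le2t\},$$
with a constant independent of $L$ and $t$. Let us apply this to $h_1,\ldots,h_{d-1}$ in turn. We get that the number to be estimated is $O(B^{(d-1)(n-u)})$ times the number of $y\in\prod\Lambda_i$ with $|y|\le2B$ and $|T_\la(y,\cdot)|\le2^{d-1}$. There are $O(B^{(d-2)u})$ such tuples in which some $y_i$ is zero. By \eqref{lower-eq}, there are only $O(1)$ others. This gives the required bound.
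\end{proof}

\subsection{Proof of Theorem \ref{level-thm}}\label{level-sec}

Let $X\sub[0,1]^r$ be the set in question, and define $K>0$ by $K^{-1}=2d\sum_j1/G_j$. Let us fix a number
$$Y>2^d(d-1)^2\de/K,$$
and set $y_s:=\min(Y/s,d/2)$ for $1\le s\le r$.

\medskip

\noindent
{\bf Step 1}. By Theorem C, the closed cone $\{\la\in\C^r \ |\ g(\la)<Ks\}$ has dimension $\le s-1$. So there is a linear map $\pi_s:\R^r\to\R^{s-1}$ whose complexified kernel meets this cone only at $0$. By compactness, for some $c>0$ we have $g\ge Ks$ on the set
$$\CC_s:=\{\la\in\R^r \ |\ |\la|=1,\ |\pi_s\la|\le c\}.$$

\medskip

\noindent
{\bf Step 2}. {\it If $\alpha,\alpha+\beta\in X$ and $P^{y_s-d}<|\beta|<P^{-y_s}$, then $|\pi_s\beta|>c|\beta|$.}

We can assume that $y_s<d/2$, so that $y_s=Y/s$. Fix $y$ such that
\begin{equation}\label{y-eq}
2^d(d-1)^2\de/(Ks)<y<y_s,
\end{equation}
and set $B=P^{y/(d-1)}\le P$. For $|h|\le B$ we have $|T_\beta(h,\cdot)|\ll P^{y-y_s}$. Since $P$ is large, this implies that $\|T_\beta(h,\cdot)\|=|T_\beta(h,\cdot)|$. Hence, for $\la=\beta/|\beta|$, every $h$ counted by $U(\beta,B)$ satisfies
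$$|T_\la(h,\cdot)|\le B^{d-1}P^{-d}|\beta|^{-1}<1.$$
Suppose that $\la\in\CC_s$. Then Lemma \ref{count-lem} with $u=\lceil Ks/(d-1)\rceil$ gives
$$U(\beta,B)\ll B^{-u}\le P^{-yKs/(d-1)^2}.$$
In view of \eqref{y-eq}, this contradicts Lemma \ref{repulsion-lem} applied with a small enough $\eps$. So $\la\notin\CC_s$, as claimed.

\medskip

\noindent
{\bf Step 3}. Let $M(x)$ be the least number of half-open cubes of side $P^{-x}$ covering $X$. We claim that
\begin{equation}\label{M-eq}
M(x')\ll P^{(s-1)(x'-x)}M(x) \quad\text{for } y_s\le x\le x'\le d-y_s.
\end{equation}
Indeed, in a given cube of side $P^{-x}$, choose a maximal set of points of $X$ at mutual distances $>P^{-x'}$. By Step 2, their images under $\pi_s$ are at mutual distances $>cP^{-x'}$. These images lie in a subset of $\R^{s-1}$ of diameter $O(P^{-x})$, so there are $O(P^{(s-1)(x'-x)})$ of them. By maximality, every point of $X$ in the cube is within $P^{-x'}$ of a chosen point, and \eqref{M-eq} follows.

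\medskip

\noindent
{\bf Step 4}. Now let $x$ run through the values
$$0\le y_r\le\ldots\le y_1\le d-y_1\le\ldots\le d-y_r\le d.$$
We have $M(0)\ll1$. At the first and the last steps we use the trivial bound $M(x')\ll P^{r(x'-x)}M(x)$. For the steps from $y_s$ to $y_{s-1}$ and from $d-y_{s-1}$ to $d-y_s$ we use \eqref{M-eq}. For the step from $y_1$ to $d-y_1$ we use \eqref{M-eq} with $s=1$. Since
$$ry_r+\sum_{s=2}^r(s-1)(y_{s-1}-y_s)=y_1+\ldots+y_r\le YH_r,$$
we obtain $M(d)\ll P^{2YH_r}$. Hence, $\meas X\ll P^{-dr+2YH_r}$. Finally,
$$2H_r\cdot2^d(d-1)^2\de/K=\theta\de,$$
so we can choose $Y$ with $2YH_r<\theta\de+\eps$. \qed

\section{The asymptotic formula}\label{formula-sec}

In this section we assume that $\theta<1$. For $q\ge1$, $a\in(\Z/q)^r$ and $\gamma\in\R^r$ we set
$$S_{a,q}:=q^{-n}\sum_{x\in(\Z/q)^n}e(a\cdot f(x)/q), \qquad I(\gamma):=\int_\BB e(\gamma\cdot f(x))\,dx.$$
The singular series and the singular integral are the limits, as $Q\to\infty$, of
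$$\fS(Q):=\sum_{q\le Q}\ \sum_{a:\ (a,q)=1}S_{a,q}, \qquad \fJ(Q):=\int_{|\gamma|\le Q}I(\gamma)\,d\gamma.$$
We denote by $\fS^*(Q)$ and $\fJ^*(Q)$ the same expressions with $|S_{a,q}|$ and $|I(\gamma)|$. For $0<\Delta<1$ let $\fM(\Delta)\sub\R^r/\Z^r$ be the union of the sets $|\alpha-a/q|\le P^{\Delta-d}$ over $q\le P^\Delta$ and $(a,q)=1$.

\subsection{Minor arcs}

The following lemma is a variant of the arguments of \cite{Dietmann} and \cite{Schindler}.

\begin{lemma}\label{minor-lem}
Set $\de_0=\Delta/(2^ddr)$. If $|S(\alpha)|\ge P^{n-\de_0}$, then $\alpha\in\fM(\Delta)$.
\end{lemma}

\begin{proof}
Set $B=P^{2^d\de_0}=P^{\Delta/(dr)}$. By \eqref{Weyl-eq}, we have $U(\alpha,B)\gg B^{-2/3}$. Each $h$ counted by $U(\alpha,B)$ gives $n$ integral linear functionals on $\R^r$, namely the coordinates of $\la\mapsto T_\la(h,\cdot)$.

We claim that together these functionals span the dual space. Otherwise, there is $\la\in\R^r$ with $|\la|=1$ such that $T_\la(h,\cdot)=0$ for all such $h$. Since the $f_i$ are linearly independent, $g\ge1$ on the unit sphere. So Lemma \ref{count-lem} with $u=1$ gives $U(\alpha,B)\ll B^{-1}$, which is a contradiction.

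Thus, there is a nonsingular integer $r\times r$ matrix $A$, with entries $O(B^{d-1})$, such that $\|A\alpha\|\le B^{d-1}P^{-d}$. By Cramer's rule, $q=|\det A|$ satisfies
$$q\ll B^{r(d-1)}, \qquad \|q\alpha\|\ll B^{r(d-1)}P^{-d}.$$
Since $B^{r(d-1)}=P^{\Delta(d-1)/d}$, this implies that $\alpha\in\fM(\Delta)$.
\end{proof}

\begin{cor}\label{minor-cor}
For every $0<\Delta<1$ there is $\eta>0$ such that
$$\int_{\alpha\notin\fM(\Delta)}|S(\alpha)|\,d\alpha\ll P^{n-dr-\eta}.$$
\end{cor}

\begin{proof}
Set $\eps=(1-\theta)\de_0/3$ and $\de_k=\de_0+k\eps$. By Lemma \ref{minor-lem}, we have $|S(\alpha)|<P^{n-\de_0}$ outside $\fM(\Delta)$. By Theorem \ref{level-thm}, the set where $P^{n-\de_{k+1}}\le|S(\alpha)|<P^{n-\de_k}$ contributes
$$\ll P^{n-\de_k}\cdot P^{-dr+\theta\de_{k+1}+\eps}\le P^{n-dr-\eps}.$$
Finitely many of these sets cover the region where $P^{n-dr-1}\le|S(\alpha)|<P^{n-\de_0}$, and the remaining points contribute at most $P^{n-dr-1}$.
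\end{proof}

\subsection{Proof of Theorems A and B}

\begin{proof}[Proof of Theorem B]
Let $0<\Delta\le1/(2r+4)$. The sets making up $\fM(\Delta)$ are disjoint and have total measure $O(P^{(2r+1)\Delta-dr})$. Splitting the sum $S(\alpha)$ into residue classes modulo $q$ and comparing with an integral (see \cite[Lem.\ 5.1]{Birch}), one gets on each of them
$$S(a/q+\beta)=P^nS_{a,q}\,I(P^d\beta)+O(P^{n-1+2\Delta}).$$
Integrating this, we obtain
\begin{align}
P^{dr-n}\int_{\fM(\Delta)}S(\alpha)\,d\alpha&=\fS(P^\Delta)\fJ(P^\Delta)+O(P^{-\Delta}),\label{major-eq}\\
P^{dr-n}\int_{\fM(\Delta)}|S(\alpha)|\,d\alpha&=\fS^*(P^\Delta)\fJ^*(P^\Delta)+O(P^{-\Delta}).\label{major-abs-eq}
\end{align}

Now fix $\Delta=1/(2r+4)$ and set $\Pi(Q)=\fS^*(Q)\fJ^*(Q)$. Let us subtract \eqref{major-abs-eq} for $\Delta/2$ from \eqref{major-abs-eq} for $\Delta$, and apply Corollary \ref{minor-cor} for $\Delta/2$. Writing $Q=P^{\Delta/2}$, we get that for some $\eta'>0$ and all large $Q$,
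$$\Pi(Q^2)-\Pi(Q)\ll Q^{-\eta'}.$$
Summing this over $Q,Q^2,Q^4,\ldots$, we see that $\Pi(Q)$ is within $O(Q^{-\eta'})$ of a finite limit. Both $\fS^*(Q)$ and $\fJ^*(Q)$ are positive and nondecreasing, so the same is true for each of them. Hence, $\fS$ and $\fJ$ converge absolutely, and
$$\fS(Q)\fJ(Q)=\fS\fJ+O(Q^{-\eta'}).$$
The left-hand side of \eqref{HL-eq} is the integral of $S(\alpha)$ over $\R^r/\Z^r$. So \eqref{HL-eq} follows from \eqref{major-eq} and Corollary \ref{minor-cor}.

For completeness, let us recall why the main term is positive when nonsingular local zeros exist. By absolute convergence, $\fS$ is the absolutely convergent product of the $p$-adic densities of $f=0$, and these are positive by Hensel's lemma. Since $I$ is integrable, the push-forward under $f$ of the Lebesgue measure on $\BB$ has a continuous density, whose value at $0$ is $\fJ$. By the implicit function theorem, this density is bounded below by a positive constant near $0$.
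\end{proof}

\begin{proof}[Proof of Theorem A]
(i) We have $G_j\ge G_1>c(d)\,rH_r$ for all $j$. So $\theta<1$, and we can apply Theorem B.

\noindent
(ii) By the main theorem of Baily and Lampert \cite{BL}, there is a constant $C'(d)$ such that $h(F)\le C'(d)\rk(F)$ for every form $F$ of degree $d$ over $\Q$. Since $H_r\le2\log(2r)$, the assertion follows from (i) with $C(d)=3c(d)C'(d)$.
\end{proof}

\end{document}
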